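# K3 surfaces in all characteristics: the orders of automorphisms and the largest finite group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all finite orders of automorphisms of K3 surfaces in characteristics 2 and 3. This completes Keum's classification and shows that 66 is the maximum in every characteristic. We also prove that a finite group acting faithfully on a K3 surface over any algebraically closed field has order at most 13,063,680. Equality holds only for $\mathrm{PGU}_4(3)$ acting on the Fermat quartic in characteristic 3.

## 1. Introduction

Let $X$ be a K3 surface over an algebraically closed field $k$ of characteristic $p\ge0$. For a finite group $G\subset\operatorname{Aut}(X)$, let $G_s$ be the subgroup acting trivially on $H^0(X,\Omega^2_X)$. Its elements are called *symplectic*. The quotient $G/G_s$ is cyclic of order $n$ prime to $p$. An automorphism or group is *tame* if its order is prime to $p$, and *wild* otherwise.

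### Known results

Let $\mathrm{Ord}_p$ be the set of finite orders of automorphisms of K3 surfaces in characteristic $p$. Keum [Ke1] proved that
$$\mathrm{Ord}_0=\{m:\varphi(m)\le 20\}.$$
He determined $\mathrm{Ord}_p$ for $p\geq5$, and the tame orders for all $p$. In [Ke2] he proved that a K3 surface with an automorphism of order 60 is unique if $p\neq2,3,5$. The wild orders for $p=2,3$ were left open, with the expectation that no new orders appear.

Over $\mathbb C$, the sharp bounds for groups are $|G_s|\le960$ (Mukai [Mu]) and $|G|\le3840$ (Kondō [Ko]). In positive characteristic, finite symplectic groups have been classified in these cases:

- tame groups, and all groups for $p\ge 11$ (Dolgachev–Keum [DK1, DK2], Ohashi–Schütt [OS]);
- groups on the supersingular surface of Artin invariant 1 [OS];
- all groups for $p=7$ (Wang–Zheng [WZ2]).

Wang and Zheng [WZ1] also bound the power of $p$ dividing $|G_s|$ for odd $p$, and Keum [Ke1, Theorem 1.7] bounds $|G|$ for $p\ge11$. To my knowledge, the maximum of $|G|$ or $|G_s|$ over all K3 surfaces was not known.

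### New results

**Theorem A.**
$$\mathrm{Ord}_2=\mathrm{Ord}_0\setminus\{16,24,32,40,48,60\},\qquad \mathrm{Ord}_3=\mathrm{Ord}_0\setminus\{27,36,54,60\}.$$
Consequently, in every characteristic, an automorphism of finite order $m$ of a K3 surface satisfies $\varphi(m)\le20$, and the largest such $m$ is 66.

**Theorem B.** Let $G$ be a finite group of automorphisms of a K3 surface $X$ in any characteristic. Then
$$|G_s|\le|\mathrm{PSU}_4(3)|=3{,}265{,}920,\qquad |G|\le|\mathrm{PGU}_4(3)|=13{,}063{,}680.$$
If the first bound is attained, then $p=3$, $X$ is the Fermat quartic and $G_s\cong \mathrm{PSU}_4(3)$. The second is attained if and only if $p=3$ and $(X,G)$ is isomorphic to the Fermat quartic with its group $\mathrm{PGU}_4(3)$ of projective automorphisms.

For surfaces of finite height, we transfer any automorphism of finite order, tame or wild, to a complex K3 surface (§3). For supersingular surfaces we use the Leech lattice, as in [OS, WZ1]. When the Artin invariant is large, the relevant lattice need not embed in the Leech lattice. We therefore apply the embedding only to small subgroups, and control the whole group by codes, a descent on the Artin invariant, and fixed point counts. No new computer calculation is used.

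## 2. Tools

For a lattice $M$, put $A_M=M^\vee/M$. The *length* of $M$ is the minimal number of generators of $A_M$. If $G$ acts on $M$, then $M^G$ is the invariant lattice and $M_G=(M^G)^\perp$. For a rational representation $W$, we likewise write $W_G$ for the sum of the nontrivial constituents. A *root* is a vector of square $-2$, and $\Phi_d$ is the $d$-th cyclotomic polynomial. From now on $p>0$.

### 2.1. Facts on K3 surfaces

**(K1)** $\operatorname{Aut}(X)$ acts faithfully on $H^2_{\text{ét}}(X,\mathbb Q_\ell)$. Characteristic polynomials are integral and agree with the crystalline ones. A number $m$ prime to $p$ lies in $\mathrm{Ord}_p$ if and only if $\varphi(m)\le20$. In particular $n\le66$. There are no wild automorphisms for $p>11$, and $25\notin\mathrm{Ord}_5$. See [Ke1, DK1].

**(K2)** A tame symplectic automorphism has order at most 8. If its order is a prime $q$, it has exactly $24/(q+1)$ fixed points. A tame symplectic group embeds in the Mathieu group $M_{23}$, and its character on $H^*(X)$ is the permutation character on 24 points [DK1; OS, Theorem 1.1]. Thus a tame symplectic group $Q$ of prime power order has order dividing $2^7$, $3^2$, $5$ or $7$. For these four orders, $\dim H^2(X)^Q$ equals $3,6,6,4$ respectively.

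**(K3)** If $g=su$ is the decomposition into commuting tame and $p$-power parts, then $\operatorname{Tr}(g\mid H^*(X))=\operatorname{Tr}(u\mid H^*(X^s))$ [DL, Theorem 3.2].

**(K4)** The Tate conjecture holds for K3 surfaces. Either $X$ has finite height $h\le10$, or $X$ is supersingular and $\operatorname{NS}(X)$ has rank 22. See [MP, KM, IIK] and the references there.

**(K5)** Let $X$ be supersingular and $N=\operatorname{NS}(X)$. Then $A_N\cong\mathbb F_p^{2\sigma}$ is a non-split quadratic space, with values in $\mathbb Z/2\mathbb Z$ if $p=2$. These properties determine the even lattice $N=N_{p,\sigma}$ of signature $(1,21)$ [RuS]. The surface with $\sigma=1$ is unique, and for $p=3$ it is the Fermat quartic.

An automorphism is symplectic if and only if it acts trivially on $A_N$. Its eigenvalues on $A_N\otimes k$ are Frobenius conjugates of its eigenvalue on $H^2(X,\mathcal O_X)$, so they all have order $n$. Since they are stable under inversion, $-1$ is a power of $p$ modulo $n$. For odd $p$, $n$ divides $p^\sigma+1$. See [Ny], and [OS, Theorem 3.1 and its proof], which includes $p=2$.

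**(K6)** Call a finite group $G\subset O(N_{p,\sigma})$ *admissible* if it acts trivially on the discriminant group and $(N_{p,\sigma})_G$ is negative definite without roots. Finite symplectic groups are admissible, because they fix an ample class. An admissible subgroup of $O(N_{2,1})$ has order at most $40320$. An admissible subgroup of $O(N_{3,1})$ embeds in $\mathrm{PSU}_4(3)$ or has order at most $1152$. This is the "only if" part of [OS, Theorem 1.2], which is proved there from exactly these lattice conditions.

### 2.2. Lattices

Let a finite group $G$ act on an even lattice $M$. The projections $M^\vee\to(M_G)^\vee$ and $M^\vee\to (M^G)^\vee$ are surjective. This gives the standard gluing statement [Ni]:

**(G)** The group $\Gamma=M/(M^G\oplus M_G)$ embeds in $A_{M_G}$ and in $A_{M^G}$, with opposite quadratic forms. Both cokernels are quotients of $A_M$. These maps commute with isometries normalizing $G$.

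A *Leech pair* $(G,L)$ is a negative definite even lattice $L$ without roots, together with a faithful action of $G$ that is trivial on $A_L$ and has $L^G=0$. If $G\subset O(M)$ is trivial on $A_M$, then $(g-1)M^\vee\subset M_G$ for all $g\in G$. So $(G,M_G)$ is a Leech pair whenever $M_G$ is negative definite without roots.

**Embedding lemma** ([GHV], with complete proofs in [MM] for rank at most 21 and in [Zh] in general). If $(G,L)$ is a Leech pair whose rank plus length is at most 24, then $G$ acts on the Leech lattice with coinvariant lattice $L$.

**Lemma 2.1.** Let $(G,L)$ be a Leech pair of rank $r\le21$ and length $a$.

1. If $r\le12$, then $|G|\le4$.
2. If $|G|=\ell$ is prime, then $\ell A_L=0$ and $a\le r/(\ell-1)$.
3. If $|G|=2$, then $(r,a)\in\{(8,8),(12,12),(16,8)\}$ or $r+a\ge25$. So $r=8$ or $r\ge12$, and $r+a\ge16$. In case $(8,8)$, $L=E_8(2)$. In case $(16,8)$, $A_L$ is a split quadratic space with values in $\mathbb Z/2\mathbb Z$.
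4. If $|G|=3$, then $r\ge12$ and $a\ge5$. If $r=12$, then $L$ is the Coxeter–Todd lattice and $G$ is its group of Eisenstein scalars of order 3.
5. If $|G|=5$, then $r\in\{16,20\}$. If $|G|=7$, then $r=18$. If $|G|=11$, then $r=20$.

*Proof.* In (2), $A_L$ is a quotient of $L^\vee/(1-\zeta_\ell)L^\vee$. The other statements follow from (2), the embedding lemma and the list of fixed sublattices of the Leech lattice [HL; HM, Table 1]. For order 3, that list gives $(r,a)=(12,6),(16,8),(18,5)$. If the embedding lemma does not apply, then $r+a\ge25$, so $r\in\{18,20\}$ and again $a\ge 5$. ∎

We also use the Frame shapes $9^3/1^3$, $9^3/3$ and $1^39^3/3^2$ of the isometries of order 9 of the Leech lattice [HL]. They show:

**(N)** An isometry of order 9 of the Leech lattice with fixed rank at least 3 has characteristic polynomial $\Phi_9^3\Phi_3\Phi_1^4$.

## 3. Surfaces of finite height

Finite height is an open condition. By spreading out and specializing, a finite group acting on a surface of finite height also acts on one over $\overline{\mathbb F}_p$, with the same symplectic subgroup. So whenever $X$ has finite height we assume $k=\overline{\mathbb F}_p$.

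Put $N=\operatorname{NS}(X)$, and write the slope decomposition as
$$H^2_{\rm cris}(X/W(k))=H_{<1}\oplus H_1\oplus H_{>1}.$$
The outer summands have rank $h$, are isotropic and dual to each other, and are orthogonal to $H_1$. The first is the Dieudonné module of the formal Brauer group. Its endomorphism algebra is a division algebra over $\mathbb Q_p$. Its automorphisms that are trivial on the tangent space $H^2(X,\mathcal O_X)$ form a pro-$p$ group.

The next result is a lattice-theoretic substitute for equivariant lifting; compare [Ja, IIK].

**Proposition 3.1.** Let $g\in\operatorname{Aut}(X)$ have finite order. Let $n$ be its order on 2-forms, and $t=np^i$ its order on $H_{<1}$. Then there is a complex K3 surface $Y$ with $\operatorname{NS}(Y)\cong N$, and an automorphism of $Y$ with the same order and characteristic polynomial as $g$. Its characteristic polynomial on the transcendental lattice $T$ is a power $\Phi_t^\mu$. Moreover:

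(a) If $-1$ is a power of $p$ modulo $n$, then $\mu\ge2$.

(b) The degree $[\mathbb Q_p(\zeta_t):\mathbb Q_p]$ divides $h$. If $t\ge3$, then $T\otimes\mathbb Z_p$ contains a unimodular lattice of rank $2h$.

(c) A finite subgroup of $\operatorname{Aut}(X)$ acting trivially on $H_{<1}$ acts faithfully and symplectically on a complex K3 surface.

*Proof.* **Eigenvalues.** The algebra $\mathbb Q_p[g]$ acts on $H_{<1}[1/p]$ through the field $\mathbb Q_p(\zeta_t)$. Since $g$ commutes with Frobenius, its characteristic polynomial there is a power of one irreducible factor of $\Phi_t$ over $\mathbb Q_p$. This gives the divisibility in (b). Under the hypothesis of (a), this factor is self-reciprocal, so it also occurs in $H_{>1}$.

For $d\ne t$, the part $\ker\Phi_d(g)$ of the cohomology has pure slope 1. Take a finite field of definition $\mathbb F_q$. By the Lefschetz formula, the Frobenius polynomial of this part is rational and independent of the cohomology theory. For each of its roots $\alpha$, the number $\alpha/q$ is therefore an algebraic integer whose conjugates all have absolute value 1. Hence it is a root of unity. By the Tate conjecture, $\ker\Phi_d(g)$ is spanned by divisor classes. So $g$ has characteristic polynomial $\Phi_t^\mu$ on $N^\perp$, and (a) holds.

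**Local lattices.** For $\ell\neq p$, put $\Lambda_\ell=H^2_{\text{ét}}(X,\mathbb Z_\ell(1))$. Let $B$ be a free $\mathbb Z_p[\zeta_t]$-module with the same characteristic polynomial as $H_{<1}$. Put
$$\Lambda_p=H_1^{F=p}\oplus(B\oplus B^\vee),$$
with the hyperbolic form on $B\oplus B^\vee$. Every $\Lambda_\ell$, including $\Lambda_p$, is unimodular, carries an action of $g$, and contains $N\otimes\mathbb Z_\ell$ primitively. At $p$, primitivity follows from the injectivity of $N/pN\to H^2_{\rm dR}(X)$ [De]. Let $T_\ell$ be the orthogonal complement of $N\otimes\mathbb Z_\ell$.

The lattice $\Lambda_2$ is even. For $p\ne2$, this follows by lifting $X$ to characteristic zero [De]. For $p=2$, use the $A_{\inf}$-cohomology of such a lift [BMS]. Its $H^2$ is a free module that specializes to $H^2_{\rm cris}$. Over the fraction field of the domain $A_{\inf}/2$, its pairing is the étale one, so it is alternating. Hence the crystalline pairing is alternating modulo 2.

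**Globalization for $t\ge3$.** Put $E=\mathbb Q(\zeta_t)$. Each $T_\ell\otimes\mathbb Q$ is the trace form of a hermitian space of rank $\mu$ over $E\otimes\mathbb Q_\ell$. For almost all $\ell$, the lattice $T_\ell$ is self-dual. By Landherr's theorem, the only obstruction to a global hermitian space with prescribed localizations is the product formula for the determinant.

Prescribe a negative definite space at all infinite places but one. At the last place, the signatures $(0,\mu)$ and $(1,\mu-1)$ give opposite signs, so one of them satisfies the product formula. Let $V$ be the resulting space. Self-dual hermitian lattices at unramified places are unique up to isometry. Hence the $\Lambda_\ell$ are the completions of a $g$-stable lattice $\Lambda\subset N_{\mathbb Q}\oplus V$.

This lattice is even and unimodular, of signature $(1,21)$ or $(3,19)$. The first is impossible modulo 8. Thus $\Lambda$ is the K3 lattice, and the rest of (b) holds by construction.

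**Globalization for $t\le2$.** Here $g=\pm1$ on every $T_\ell$, hence on $A_N$. If necessary, replace $B\oplus B^\vee$ by the even unimodular lattice of the same rank and the other determinant. Then every $\Lambda_\ell$ is a completion of the K3 lattice $\Lambda$. So $N$ embeds primitively in $\Lambda$ everywhere locally. It does so globally, because $\Lambda$ is unique in its genus. Extend $g|_N$ by $\pm1$ on the complement.

**The surface.** In both cases put $T=N^\perp\subset\Lambda$. Choose a very general period in an eigenspace of $g$ on $T\otimes\mathbb C$ that contains positive vectors. This gives $Y$ with $\operatorname{NS}(Y)=N$. The Hodge isometry $g$ fixes an ample class of $X$, which has positive square and is orthogonal to no root of $N$. After changing the marking, this class is ample on $Y$. The Torelli theorem now realizes $g$ on $Y$.

The argument for $t=1$ applies simultaneously to all elements of a group as in (c). ∎

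## 4. Proof of Theorem B

Characteristic zero is covered by [Mu, Ko].

Suppose $X$ has finite height, and let $G_0$ be the kernel of $G$ on $H_{<1}$. By Proposition 3.1(c) and Mukai's theorem, $|G_0|\le960$. The quotient $G_s/G_0$ is a $p$-group inside a division algebra, so it is cyclic or generalized quaternion. Its elements have order at most 16, by Proposition 3.1(b) and $h\le10$. Hence $|G_s|\le960\cdot32$ and $|G|\le 960\cdot32\cdot66=2{,}027{,}520$.

For the rest of this section $X$ is supersingular and $N=\operatorname{NS}(X)$. The tame Sylow subgroups of $G_s$ are bounded by (K2). It remains to bound $n$ and the wild Sylow subgroup.

### 4.1. The non-symplectic part

**Lemma 4.1.** Let $Q$ be a tame Sylow subgroup of $G_s$. Then $2\sigma\le\operatorname{rk}N^Q$. If $|Q|=7$, then $\varphi(n)\le2$. If $|Q|=5$ or $9$, then $\varphi(n)\le4$.

*Proof.* Over $\mathbb Z_p$ we have $N=N^Q\oplus N_Q$. Since $Q$ is trivial on $A_N$, the group $A_N$ is the discriminant group of the first summand. This proves the first claim.

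By the Frattini argument, some tame element $g$ normalizing $Q$ generates $G/G_s$. By (K5), $g$ has an eigenvalue of order $n$ on $N^Q$. It also fixes an ample class in $N^Q$. So $\varphi(n)<\operatorname{rk}N^Q$ if $n>1$, and (K2) gives the result. ∎

### 4.2. Wild Sylow subgroups for odd $p$

**Proposition 4.2.** A Sylow $p$-subgroup $S$ of $G_s$ has order at most $3^6$, $5^3$, $7$, $11$ for $p=3,5,7,11$ respectively.

*Proof.* Let $p\ge5$, and let $\chi$ be the character of $S$ on $N$. By (K1), $S$ has exponent dividing $p$. By Lemma 2.1(5), the values of $\chi$ on nontrivial elements lie in $\{2,-3\}$, $\{1\}$, $\{0\}$ for $p=5,7,11$ respectively. We use Blichfeldt's argument. The virtual characters $(\chi-2)(\chi+3)$, $\chi-1$ and $\chi$ respectively vanish away from the identity. So $|S|$ divides $500$, $21$ or $22$.

Let $p=3$. The group $S$ acts faithfully on the 21-dimensional complement of an invariant ample class. Every finite 3-subgroup of $\mathrm{GL}_{21}(\mathbb Q)$ is conjugate into Minkowski's group $\mathbb F_3^{10}\rtimes P$, acting monomially on $\mathbb Q(\zeta_3)^{10}\oplus\mathbb Q$ [Se, §1]. Here $P=C_3\wr C_3$ has order 81 and permutes nine coordinates, arranged in three blocks of three.

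Let $C=S\cap\mathbb F_3^{10}$, and let $\bar S$ be the image of $S$ in $P$. By Lemma 2.1(4), $C$ is an $\bar S$-invariant ternary code of minimum weight at least 6. By the Griesmer bound, such a code has dimension at most 4 in length 10, and at most 1 in length 7 or less.

Suppose $\pi\in\bar S$ rotates one block and fixes the other coordinates. Then $(\pi-1)C=0$, so all words are constant on that block. The words vanishing on it form a code of length 7. Hence $\dim C\le2$.

Suppose $\pi\in \bar S$ rotates two blocks and fixes the other coordinates. Then $(\pi-1)C$ has length 6, so its dimension is at most 1. A $\pi$-invariant word is determined by its two values on those blocks, since only four coordinates remain. Hence $\dim C\le3$.

If $|\bar S|=81$, the first case occurs. If $|\bar S|=27$, then $\bar S$ meets the base group $C_3^3$ in at least 9 elements, so one of the two cases occurs. If $|\bar S|\le9$, use $\dim C\le 4$. In all cases $|S|=|C||\bar S|\le3^6$. ∎

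### 4.3. Characteristic 2

We pass to overlattices, an idea used for odd $p$ in [WZ1]. We lower $\sigma$ one step at a time. If no step preserves the group, the roots that obstruct the descent force the group to be small.

**Proposition 4.3.** Let $K\subset O(N_{2,\sigma})$ be admissible. Then either $|K|\le40320$, or $|K|$ is divisible by neither $7$ nor $2^{16}$.

*Proof.* Write $N=N_{2,\sigma}$ and use induction on $\sigma$. The case $\sigma=1$ is (K6), so let $\sigma\ge2$.

Each nonzero isotropic $x\in A_N$ defines an overlattice $N_x\cong N_{2,\sigma-1}$ containing $N$ with index 2. The group $K$ acts on $N_x$, trivially on its discriminant group. Let $R_x$ be the set of roots of $(N_x)_K$. None of them lies in $N$, so all lie in the class $x$. Sums and differences of two of them lie in $N_K$, and therefore are not roots. Hence
$$R_x=\{\pm e_1,\dots,\pm e_{k_x}\}$$
with pairwise orthogonal $e_i$. Let $W_x$ be the group generated by the reflections in the $e_i$. It is normalized by $K$.

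*Descent.* Suppose $K\cap W_x=1$ for some $x$. Let $K'$ be the stabilizer of $\{e_1,\dots,e_{k_x}\}$ in $W_xK$. Then $K'\cong W_xK/W_x\cong K$. The group $K'$ is trivial on $A_{N_x}$, and it fixes $N^K$ and $\sum e_i$. So $(N_x)_{K'}$ is negative definite without roots. Thus $K'$ is admissible, and the induction hypothesis applies.

We may therefore assume $K\cap W_x\ne1$ for every nonzero isotropic $x$. Applying Lemma 2.1(3) to an involution in this intersection gives
$$k_x\ge8\quad\text{for all }x.$$

*No element of order 7.* Isotropic vectors span $A_N$, and every $R_x$ is nonempty. So $L^*=N^\vee\cap(N_K\otimes\mathbb Q)$ surjects onto $A_N$. Suppose $\gamma\in K$ has order 7. Summing over $\langle\gamma\rangle$ shows that $(L^*)^\gamma$ also surjects onto $A_N$. But by Lemma 2.1(5) its rank is at most $21-18=3<2\sigma$. This is a contradiction.

*The Sylow 2-subgroup.* Choose isotropic $x,y\in A_N$ that are not orthogonal, and fix $f\in R_y$. For $e_i\in R_x$ we have $e_i\cdot f\in\frac12+\mathbb Z$. Bessel's inequality in the definite space $N_K\otimes\mathbb R$ gives
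$$\frac{k_x}{8}\le\sum_i\frac{(e_i\cdot f)^2}{2}\le2.$$
So $k_x\le16$. By symmetry $k_y\le16$, that is, $|R_y|\le32$.

Let $S$ be a Sylow 2-subgroup of $K$. The stabilizer $S_f$ has index at most $2^5$. Choose the signs of the $e_i$ so that $e_i\cdot f>0$. Then $S_f$ permutes $e_1,\dots,e_{k_x}$.

There is a subgroup $S'\subset S_f$ of index at most $2^7$ with at least eight orbits on these vectors:

- If $k_x<16$, then $S_f$ preserves a subset of size 8. Take its pointwise stabilizer.
- If $k_x=16$, then $S_f$ preserves a partition into two sets of size 8. Take the stabilizer of one point in each. It has index at most $16\cdot8$. It has at least four orbits on each set, since 7 is not a sum of fewer than three powers of 2.

The orbit sums are linearly independent $S'$-invariant vectors of $N_K\otimes\mathbb Q$. So $\operatorname{rk}N_{S'}\le13$. If this rank is at most 12, then $|S'|\le4$ by Lemma 2.1(1). If it is 13, then $N_{S'}\otimes\mathbb Q$ has a one-dimensional constituent, because irreducible rational representations of 2-groups have 2-power dimension. The kernel of that constituent has index 2 and coinvariant rank at most 12, so $|S'|\le8$.

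Altogether $|S|\le2^{5+7+3}=2^{15}$. ∎

### 4.4. The bounds

Combine (K2), Lemma 4.1 and Propositions 4.2 and 4.3 with $n\le66$ and $p\nmid n$.

- **$p\ge5$.** We have $|G_s|\mid 2^73^25^37=1{,}008{,}000$ if $p=5$, and $|G_s|\mid443{,}520$ otherwise. If $p\neq 7$ and $7\mid|G_s|$, then $n\le6$. In all other cases $|G_s|\le144{,}000$. So $|G|\le 66\cdot144{,}000=9{,}504{,}000$.
- **$p=2$.** Either $|G_s|\le40320$, or $|G_s|$ divides $2^{15}\cdot45=1{,}474{,}560$. If 5 or 9 divides $|G_s|$, then $n\le5$. Otherwise $|G_s|\le 3\cdot2^{15}$. So $|G|\le7{,}372{,}800$.
- **$p=3$.** We have $|G_s|\mid2^73^6\cdot5\cdot7=3{,}265{,}920$. If $7\mid|G_s|$, then $n\le4$. If $7\nmid|G_s|$ and $5\mid|G_s|$, then $|G|\le466{,}560\cdot10$. Otherwise $|G|\le93{,}312\cdot66$.

This proves both inequalities. Equality in either forces $p=3$ and $|G_s|=3{,}265{,}920$. Equality in the second also forces $n=4$.

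### 4.5. The case of equality

Let $p=3$ and $|G_s|=3{,}265{,}920$. A Sylow 2-subgroup of $G_s$ has order $2^7$, so Lemma 4.1 and (K2) give $2\sigma\le3$. Thus $X$ is the Fermat quartic, and $G_s\cong\mathrm{PSU}_4(3)$ by (K6).

The Fermat quartic is the Hermitian surface over $\mathbb F_9$, and its projective automorphism group is $\mathrm{PGU}_4(3)$. The simple subgroup $\mathrm{PSU}_4(3)$ is necessarily symplectic. So both bounds are attained. Let $D_0$ be the hyperplane class. It has degree 1 on a line, so $|\det D_0^\perp|=9\cdot4=36$.

Now let $G$ be any group attaining the second bound. By (G), the embedding lemma applies to $N_{G_s}$. Up to isometry of the Leech lattice, only one fixed sublattice of rank at least 3 has $\mathrm{PSU}_4(3)$ in its pointwise stabilizer, and it has rank 3 [HM, Table 1, no. 163]. Hence $N^{G_s}=\mathbb ZD$ with $D$ ample, and $D^\perp\cong D_0^\perp$.

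Since $n=4$, the group $G$ fixes no nonzero element of $A_N$. So $D/3\notin N^\vee$, and $D\cdot N=\mathbb Z$. Then $36=9D^2$, so $D^2=4$. The lattice $N$ is obtained by gluing $\mathbb ZD$ to the 2-part $\mathbb Z/4$ of $A_{D^\perp}$. This gluing is unique up to sign, so $(N,D)\cong(N,D_0)$.

By Saint-Donat's numerical criterion [SD], $D$ is very ample. The resulting quartic has 112 lines, because lines correspond to roots of degree 1. By [RaS], a smooth quartic with 112 lines in characteristic 3 is projectively equivalent to the Fermat quartic. This identifies $G$ with a subgroup of $\mathrm{PGU}_4(3)$, and the orders agree. Theorem B is proved. ∎

## 5. Proof of Theorem A: orders that do not occur

### 5.1. Setup

Let $p\in\{2,3\}$. Let $g=su$ be a wild automorphism, with tame part $s$ and $p$-power part $u$. Let $v\in\langle u\rangle$ have order $p$, and let $n$ be the order of $g$ on 2-forms.

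If $X$ is supersingular, put $M=\operatorname{NS}(X)$. If $X$ has finite height, put $M=H^2(Y,\mathbb Z)$, with $Y$, $T$ and $t$ as in Proposition 3.1. In both cases $M$ has rank 22, $g$ has the same characteristic polynomial on $M$ as on $H^2(X)$, and $u$ is trivial on $A_M$. Also $M^g\neq0$. Put
$$L=M_v,\qquad r=\operatorname{rk}L,\qquad a=\text{the length of }L.$$
Call $v$ *algebraic* if $X$ is supersingular or $v$ is trivial on $T$. In that case $(\langle v\rangle,L)$ is a Leech pair, and Lemma 2.1 applies.

Decompose $M\otimes\mathbb Z_p=\bigoplus M^{(d)}$ orthogonally, according to the order $d$ of the eigenvalues of $s$. Do the same for $L$, and let $a_d$ be the length of $L^{(d)}$. By (K5), $M^{(d)}$ is unimodular for $d\ne n$. So
$$a=\sum a_d,\qquad a_d\le\frac{\operatorname{rk}L^{(d)}}{p-1},\qquad a_d\le\operatorname{rk}M^{(d)}-\operatorname{rk}L^{(d)}\quad(d\ne n).\tag{1}$$

**Lemma 5.1.** Let $\gamma\in\langle g\rangle$ be tame and symplectic of prime order $q$. Let $C\subset\langle g\rangle$ be the largest subgroup of order prime to $q$. Let $\Pi$ be the permutation representation of $C$ on $X^\gamma$. Then there is a rational representation $W$ of $C$, with $\dim W=\dim\Pi=24/(q+1)$, such that
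$$M_\gamma\otimes\mathbb Q\cong W\otimes\mathbb Q(\zeta_q),\qquad (M^\gamma\otimes\mathbb Q)\oplus\mathbb Q^2\cong W\oplus\Pi .$$
In particular $C$ acts faithfully on $W\oplus\Pi$, and
$$r=q\dim W_v+\dim\Pi_v,\qquad\dim W^C+\dim\Pi^C\ge3.\tag{2}$$

*Proof.* The first isomorphism defines $W$, since $|C|$ is prime to $q$. For $x\in C$, the tame part of $\gamma x$ has fixed locus inside the finite set $X^\gamma$. So (K3) gives
$$2+\operatorname{Tr}(x\mid M^\gamma)-\operatorname{Tr}(x\mid W)=\operatorname{Tr}(x\mid\Pi).$$
This is the second isomorphism. The dimensions follow from (K2). ∎

We describe rational representations of cyclic groups by their characteristic polynomials.

### 5.2. Reduction to a finite list

By (K1), the order of $s$ lies in $\mathrm{Ord}_0$. Going through these tame orders shows that any order not listed in Theorem A is a multiple of one of the following:

| $p$ | orders with $\varphi\le20$ | orders with $\varphi>20$ |
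|---|---|---|
| 2 | $16,\ 24,\ 40,\ 60$ | $8q$ with $q\ge7$ prime; $4m$ with $m=13,17,19,21,25,27,33$ |
| 3 | $27,\ 36,\ 60$ | $9q$ with $q\ge5$ prime; $3m$ with $m=13,17,19,25,28,32,44$ |

By Proposition 3.1, the orders in the last column do not occur in finite height.

Order 60 does not occur in finite height either. By [Ke2, Theorem 0.1 and Lemma 2.3], a complex automorphism of order 60 has order 12 on 2-forms and characteristic polynomial $\Phi_{60}\Phi_{12}\Phi_1^2$. So $t=12$ and $\mu=1$. But $(p,n)$ is then $(2,3)$ or $(3,4)$, contradicting Proposition 3.1(a).

Thus for order 60, and for the last column, we may assume that $X$ is supersingular.

### 5.3. Characteristic 2

**Order 16.** Suppose $v$ is not algebraic. Then $t=16$. By Proposition 3.1, $T=L$ has rank 16 and is unimodular at 2. It is also unimodular at odd primes, being an eigenlattice of an involution. So $M^v$ is even and unimodular of signature $(1,5)$, which is impossible.

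Hence $v$ is algebraic, and $r\in\{8,16\}$. The Weyl group of $E_8$ has no element of order 16, so $r=16$ by Lemma 2.1(3). Put $S=M^v$, of signature $(1,5)$, and apply (G).

We have $\dim_{\mathbb F_2}\Gamma\le6$. The group $A_L/\Gamma$ has trivial $g$-action, and $L^\vee$ has two generators over $\mathbb Z[\zeta_{16}]$. So $\dim A_L/\Gamma\le2$, and $a\le8$. By Lemma 2.1(3), $a=8$ and $A_L$ is split with values in $\mathbb Z/2\mathbb Z$. Moreover $\dim\Gamma=6$.

Thus $\Gamma\cong\frac12S/S$. It follows that $S=S_0(2)$ with $S_0$ even, and that $\Gamma\cong S_0/2S_0$ with the form $x^2/2 \bmod 2$. The group $A_{S_0}\cong A_S/\Gamma$ is killed by 2, by (G). Its dimension is that of the radical of the bilinear form on $\Gamma$. This dimension is even, and at most $\dim\Gamma^\perp=2$. It is nonzero, because $S_0$ has signature $(1,5)$.

So the radical is $\Gamma^\perp$, and $S_0\cong U\oplus D_4$ by Nikulin's classification of 2-elementary lattices [Ni]. For this lattice, the quadratic form on $S_0/2S_0$ vanishes on the radical, and the quotient is non-split. But that quotient is $\Gamma/\Gamma^\perp$, which is split because $A_L$ is. This is a contradiction.

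**Order $8q$, with $q$ an odd prime.** Let $\gamma=s$.

Suppose $\gamma$ is not symplectic. We claim that $X/\langle\gamma\rangle$ is rational. A nonzero pluricanonical form on its resolution would pull back to a nowhere vanishing form on $X$. Then $\gamma$ would fix no curve, and the quotient would have canonical singularities. So $\gamma$ would have determinant 1 at each fixed point. As $\gamma$ is not symplectic, it would act freely, contradicting $q\nmid\chi(\mathcal O_X)=2$. So the resolution has Kodaira dimension $-\infty$ and $b_1=0$, which proves the claim.

Now $u$ gives an element of order 8 of the plane Cremona group. In characteristic $p$ that group has no element of order $p^3$ [Do, Theorem 1].

So $\gamma$ is symplectic, $n=1$, and $q\in\{3,5,7\}$. Apply Lemma 5.1. The element $v=u^4$ is trivial on $\Pi$, as there are at most six fixed points. So $\Phi_8$ occurs in $W$, necessarily exactly once. Hence $q\ne7$ and $r=4q$. The factor $\Phi_8$ occurs only once in the characteristic polynomial of $g$, so $v$ is algebraic by Proposition 3.1(a).

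By (1), $q=3$ gives $r=12$ and $a\le4+4$, while $q=5$ gives $r=20$ and $a\le4$. Both contradict Lemma 2.1(3).

In the remaining cases $X$ is supersingular.

**Order $4m$, with $m=13,17,19,25,27$.** Since $\varphi(4m)>21$, the element $v$ is trivial on $\ker\Phi_m(s)\ne0$. For $m\ge17$ this gives $r\le5$. For $m=13$ we have $n=13$ and $L\subset M^s$, so (1) gives $r+a\le10$. Both contradict Lemma 2.1(3).

**Order 132.** If $s$ has an eigenvalue of order 33, the same argument gives $r\le1$. Otherwise $n=11$, so the element of order 3 is symplectic and has coinvariant rank 12. Its coinvariant space meets that of the element of order 11 trivially, and the latter has dimension at least 10. This contradicts $M^g\ne0$.

**Order 84.** Since $-1$ is not a power of 2 modulo 7, the element of order 7 is symplectic. Apply Lemma 5.1, with $\dim W=\dim\Pi=3$. As $v$ is trivial on $\Pi$, the representation $W$ contains $\Phi_4$. The element of order 3 is then trivial on $W$, so it permutes the three fixed points cyclically. Thus $\dim W^C+\dim\Pi^C\le2$, contradicting (2).

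**Order 60.** By (K2) and (K5), $n=3$ or $n=5$.

*Case $n=3$.* Apply Lemma 5.1 with $q=5$. Here $\dim W_v\in\{0,2,4\}$ and $\dim\Pi_v\in\{0,2\}$. By (2) and Lemma 2.1(3), $r=12$ or $r=20$.

If $r=12$, then $u$ is a 4-cycle on the four fixed points, and (2) forces $W=\Phi_4\Phi_1^2$. The element of order 3 then acts trivially on $W\oplus\Pi$, a contradiction.

If $r=20$, then $W^C=0$, so $C$ has at least three orbits on the four points. The element of order 3 must therefore act nontrivially on $W$, so $W=\Phi_{12}$. Now (1) gives $a=a_3\le4$, contradicting Lemma 2.1(3).

*Case $n=5$.* Apply Lemma 5.1 with $q=3$, and let $\delta\in C$ have order 5. Since $\dim W=\dim\Pi=6<\varphi(20)$, the element $v$ is trivial on $M_\delta$. So $L\subset M^\delta$, and (1) gives
$$16\le r+a\le\operatorname{rk}M^\delta=22-3\dim W_\delta-\dim\Pi_\delta .$$
Hence $W_\delta=0$, and $\delta$ is a 5-cycle on the six points. Then $r+a\le18$, so $r=8$. But $v$ is now trivial on $\Pi$, so $3\mid r$ by (2). This is a contradiction.

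### 5.4. Characteristic 3

**Order 27.** The factor $\Phi_{27}$ occurs exactly once, so $v$ is algebraic by Proposition 3.1(a). The lattice $L$ has rank one over $\mathbb Z[\zeta_{27}]$, and $g^3$ is trivial on the rank 4 lattice $M^v$. By (G), $A_L$ is killed by $(g-1)(g^3-1)$, which has norm $3^4$. So $a\le4$, contradicting Lemma 2.1(4).

**Lemma 5.2.** If $u$ has order 9 and $v$ is algebraic, then $r=18$.

*Proof.* The rank $r$ is a multiple of 6, and $r\ge12$. Suppose $r=12$. By Lemma 2.1(4), $u$ is a complex linear automorphism of the six-dimensional Eisenstein Coxeter–Todd lattice, and $u^3$ is a scalar of order 3. So some primitive ninth root of unity is an eigenvalue of multiplicity at least 2.

The automorphism group of this Eisenstein lattice is the reflection group $G_{34}$, with degrees $6,12,18,24,30,42$. By [Sp, Theorem 3.4], the multiplicity is at most the number of degrees divisible by 9, which is 1. ∎

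**Order 36.** Let $\iota=g^{18}$. Here $n\mid4$, so Proposition 3.1(a) applies in finite height. Thus either $v$ is algebraic and $r=18$, or $t\in\{9,18\}$ and $r\ge12$.

Suppose $\iota$ is symplectic. The eigenvalues of $g$ on the rank 8 lattice $M_\iota$ have order 4 or 12, so $v$ is trivial on it. Then (2) with $q=2$ gives $r\le4$, a contradiction.

So $n=4$. This excludes $t\in\{9,18\}$, so $v$ is algebraic and $M^v$ has rank 4. In finite height, $M^v$ would contain both an ample class and $T$, and $\operatorname{rk}T\ge4$ by Proposition 3.1(a). Hence $X$ is supersingular. Also $\sigma$ is odd, since $4\mid3^\sigma+1$.

The characteristic polynomial of $g$ on $M_\iota$ divides $\Phi_{36}\Phi_4$, because $L$ has rank 18 and $M^v$ has rank 4 with a nonzero invariant vector. By (K5), $A_M$ is a quotient of $M_\iota^\vee/(3,u-1)M_\iota^\vee$. Each of the two possible cyclotomic factors contributes at most 2 to the dimension of this space. So $2\sigma\le4$, and $\sigma=1$.

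By (G), the embedding lemma now applies to $M_u$. By (N), $u$ has characteristic polynomial $\Phi_3\Phi_1^2$ on $M^v$. Since $M^u$ has rank 2 and contains a $g$-invariant vector, $\Phi_4$ does not occur for $g$. Hence $M_\iota=\ker\Phi_{36}(g)$, and $M^\iota$ has signature $(1,9)$.

The lattice $M^\iota$ is unimodular away from 2. By (G), $A_{M^\iota}$ is the 2-part of $A_{M_\iota}$, and it is killed by 2. So it is a vector space over $\mathbb F_2[u]/\Phi_9(u)=\mathbb F_{64}$, of dimension at most 1.

Suppose it is nonzero. Its quadratic form modulo $\mathbb Z$ is an invariant linear form, hence zero. So it is a six-dimensional quadratic space over $\mathbb F_2$. It is non-split, since $O_6^+(2)\cong S_8$ has no element of order 9. Milgram's formula then says that the signature of $M^\iota$ is 4 modulo 8, which is false.

So $M^\iota$ is unimodular. Then $(\langle v\rangle,(M^\iota)_v)$ is a Leech pair of rank $18-12=6$, contradicting Lemma 2.1(4).

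In the remaining cases $X$ is supersingular, so $r\ge12$ and $a\ge5$.

**Order $9q$, with $q\ge5$ prime.** The element $s$ is trivial on $L$, because $\varphi(9q)>21$. By Lemma 5.2, $M^v$ has rank 4. It contains an invariant vector, so $s$ is trivial on it too. This contradicts faithfulness.

**Order $3m$, with $m=13,17,19,25,32$.** Since $\varphi(3m)>21$, the element $v$ is trivial on $\ker\Phi_m(s)$, which has rank at least 12. So $r\le9$, a contradiction.

**Order 132.** Here $11\mid n$, but $-1$ is not a power of 3 modulo 11.

**Order $12q$, with $q=5,7$.** Let $\gamma$ and $\iota$ be elements of $\langle g\rangle$ of orders $q$ and 2. By (K2), they are not both symplectic.

*Neither is symplectic.* Then $n=4q$. The value $n=20$ is excluded by (K5). If $n=28$, then $v$ is trivial on $\ker\Phi_{28}(s)\neq0$, so $r\le9$.

*Only $\iota$ is symplectic.* Apply Lemma 5.1 to $\iota$, so that $W=M_\iota\otimes\mathbb Q$ and there are eight fixed points. The eigenvalues of $g$ on $W$ have order 4, 12 or 20. If order 20 occurs, then $W_v=0$ and $r\le4$, which is impossible. So $\gamma$ is trivial on $W$, and $\dim W_v\in\{0,4,8\}$.

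Then $\gamma$ is a single $q$-cycle on the eight points, and $v$ fixes the points of this cycle. So $\dim\Pi_v\le2$, and (2) together with $r\ge12$ gives $r\ge16$. Also $L\subset M^\gamma$, which has rank $23-q\le18$. Since $q\mid n$, (1) gives $a\le2$, a contradiction.

*Only $\gamma$ is symplectic.* Apply Lemma 5.1 to $\gamma$. Since $n=4$, the representation $W\oplus\Pi$ has an eigenvalue of order divisible by 4. Since $r\ge12$, we have $W_v\ne0$. For $q=7$ these two conditions are incompatible, because $\dim W=3$ and there are only three fixed points. So $q=5$.

If $W^C\ne0$, then $\dim W_v=2$ and $W$ has no eigenvalue of order divisible by 4. So $C$ acts on the four points through a 4-cycle. Then $\Pi_v=0$ and $r=10$, a contradiction.

If $W^C=0$, then $C$ has at least three orbits on the four points, so it acts on them with order at most 2. The two conditions then force $W=\Phi_{12}$. By (1), $a=a_4\le2$, a contradiction.

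All orders in the table are now excluded.

## 6. Proof of Theorem A: orders that occur

The tame orders occur by (K1). Every wild order listed in Theorem A divides one of
$$8,\,20,\,26,\,28,\,30,\,34,\,36,\,38,\,42,\,44,\,50,\,54,\,66\quad(p=2),$$
$$18,\,30,\,42,\,48,\,66\quad(p=3).$$
Order 8 occurs for $p=2$, because $\operatorname{Aut}(S_6)$ acts on the surface with $\sigma=1$ [OS, Theorem 1.2]. We give equations for the other orders. Several are variants of Keum's tame examples [Ke1, §3]. In this section $t$ is a coordinate.

**Characteristic 2.**

1. Take $y^2+y=x^3+f(t)$, where $f=t^m$ for $m=7,9,11$, and $f=t^5+t^{-5}$ for $m=5$. The maps $(x,y)\mapsto(x+1,y+x+\zeta_3)$ and $(x,y)\mapsto(\zeta_3x,y+1)$ have orders 4 and 6. Each commutes with $t\mapsto\zeta_mt$. This gives the orders $20,28,36,44,30,42,66$.

2. Take $y^2+t^cy=x^3+tx$ with $c=4,5$, and let $\zeta=\zeta_{4c-3}$. The map $(x,y,t)\mapsto(\zeta x,\zeta^{2c}y,\zeta^2t)$ commutes with $y\mapsto y+t^c$. This gives $26$ and $34$.

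3. Take $y^2+ty=x^3+t^{11}$, and let $\zeta=\zeta_{27}$. The map $(x,y,t)\mapsto(\zeta^2x,\zeta^3y,\zeta^3t)$ commutes with $y\mapsto y+t$. This gives $54$.

4. Take $w^2+y^3w=xyz^4+x^5z$ in $\mathbb P(1,1,1,3)$, and let $\zeta=\zeta_{19}$. The map $(x,y,z,w)\mapsto(\zeta x,\zeta^4y,z,\zeta^{12}w)$ commutes with $w\mapsto w+y^3$. This gives $38$.

5. Take $w^2+x^3w=xy^5+yz^5$ in $\mathbb P(1,1,1,3)$, and let $\zeta=\zeta_{25}$. The map $(x,y,z,w)\mapsto(x,\zeta^5y,\zeta^{-1}z,w)$ commutes with $w\mapsto w+x^3$. This gives $50$.

**Characteristic 3.**

6. Take $y^2=x^3-x+t^m$ with $m=7,10,11$. The map $(x,y,t)\mapsto(x+1,-y,\zeta_mt)$ has order $42,30,66$ respectively.

7. Take $y^2=x^3-t^2x+t^{11}$, and let $\zeta=\zeta_{16}$. The map $(x,y,t)\mapsto(\zeta^2x,\zeta^3y,\zeta^2t)$ commutes with $x\mapsto x+t$. This gives $48$.

8. Take $y^2=x^3-x+f(t)$ with $f=t^7-t^5$. Put $b=t^2+t$. Then $f(t+1)-f(t)=b^3-b$, so $(x,y,t)\mapsto(x-b,-y,t+1)$ is an automorphism. Its cube is $(x+1,-y,t)$, so its order is $18$.

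It remains to check that the minimal models are K3 surfaces. The maps above are then regular automorphisms of them.

By the Jacobian criterion, surface 5 is smooth, and surface 4 has a single singular point, a node at $(0:0:1:0)$. Both are sextics in $\mathbb P(1,1,1,3)$, so their minimal resolutions are K3 surfaces.

The other examples are Weierstrass equations with $\deg a_i\le2i$. For $m=5$ in example 1, use the form $y^2+t^3y=x^3+t^{11}+t$. Such an equation defines a K3 surface if it is minimal at every place of $\mathbb P^1$, where the coefficients at infinity are $\tau^{2i}a_i(1/\tau)$.

Each discriminant is a nonzero monomial in $t$, so only $t=0$ and $t=\infty$ need checking. At each of these places, one of the following holds:

- the discriminant has valuation less than 12;
- $a_4$ or $a_6$ has valuation 1;
- $p=2$ and the equation is $y^2+\tau^6y=x^3+\tau^j$ with $j=3$ or $5$;
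- $p=3$ and the equation is $y^2=x^3-\tau^8x+\tau^5+O(\tau^7)$.

The equation is minimal in the first two cases. In the third, a coordinate change making each $a_i$ divisible by $\tau^i$ would alter $a_6$ modulo $\tau^6$ only by a square. In the fourth, it would alter $a_6$ modulo $\tau^6$ only by a cube. Neither removes the leading term. So all the equations are minimal, and Theorem A is proved. ∎
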